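\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}

\def\oM{\overline{\mathcal{M}}}
\def\cM{{\mathcal{M}}}
\def\cF{{\mathcal{F}}}
\def\cY{{\mathcal{Y}}}
\def\cZ{{\mathcal{Z}}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\hh{{\mathsf{h}}}
\def\vv{{\mathsf{v}}}
\def\qed{{\hfill $\Diamond$}}

\newtheorem{definition}{Definition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\title{Fine moduli spaces of curves are not uniruled\\ in large genus and characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\vspace{-20pt}

\begin{abstract}
A height inequality of Bogomolov-Miyaoka-Yau type is proven for families of
curves with level structure in characteristic $p>(2g)^{3g}$. As a consequence,
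for large genus $g$ and every level $n\geq 3$, the rational and elliptic curves
are not Zariski dense in the moduli space $\cM_g[n]$. In particular,
$\cM_g[n]$ is not uniruled, even inseparably. The required effective divisors
on $\oM_g$ are constructed in the Appendix.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

\subsection{Level structures}
Let $k$ be an algebraically closed field of characteristic $p>0$. For
$n\geq 3$ prime to $p$, let $\cM_g[n]$ be the moduli space over $k$ of
nonsingular curves of genus $g$ with a symplectic basis of the $n$-torsion of
the Jacobian. The space $\cM_g[n]$ is a nonsingular quasi-projective variety,
and the morphism to the moduli stack,
$$\cM_g[n]\rightarrow \cM_g\, ,$$
is finite and \'etale \cite{DM}.

Over $\C$, the moduli space of curves is of general type for $g\geq 24$ by
\cite{EH,HM}. Hence, neither $\cM_g$ nor $\cM_g[n]$ is covered by rational
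curves. In characteristic $p$, pluricanonical forms obstruct only
{\em separable} unirulings. The difficulty persists for large $p$: every Fermat
surface is unirational in infinitely many characteristics \cite{Shioda}.
Whether the moduli spaces of curves of large genus are uniruled in
characteristic $p$ has, to our knowledge, been open both for $\cM_g$ and for
$\cM_g[n]$ with $n$ fixed. We answer the question for $\cM_g[n]$ in all but
finitely many characteristics.

\begin{theorem}\label{main}
There is an integer $g_0$ with the following property. For $g\geq g_0$ and
$p>(2g)^{3g}$, there exists a proper closed subset $\cZ\subset \cM_g$ such
that, for all $n\geq 3$ prime to $p$, every curve of geometric genus $0$ or $1$
in $\cM_g[n]$ lies over $\cZ$. In particular, $\cM_g[n]$ is neither uniruled
nor unirational.
\end{theorem}

\noindent The curves in Theorem \ref{main} are {\em not} assumed to be complete.

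\subsection{Nodes}
Let $B$ be a nonsingular projective curve of genus $q$ over $k$. By a
{\em family}, we will always mean a family of stable curves of genus $g\geq 3$,
$$f:X\rightarrow B\, ,$$
with nonsingular generic fiber. Let $\omega$ be the relative dualizing sheaf.
The class $\omega$ is nef, and the height
$$\kappa=\omega^2$$
is positive unless $f$ is isotrivial \cite{Szpiro}. The family is
{\em separable} if the Kodaira-Spencer class of the generic fiber is nonzero.

At a node $e$ of a fiber, $X$ has a local equation
$$xy=t^{\ell_e}\, ,$$
where $t$ is a uniformizer on $B$. The integer $\ell_e$ is the {\em thickness}
of $e$. A {\em subcurve} $U$ is a union of irreducible components of a fiber.
The {\em boundary} $\partial U$ is the set of nodes with exactly one branch
in $U$.

\begin{definition}
A node $e$ is {\em thin} if $\ell_e\leq 2$ and {\em thick} otherwise. A node is
{\em lone} if it is nonseparating and does not belong to a pair of
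nonseparating nodes which disconnects the fiber.
\end{definition}

\begin{definition}
For a node $e$ which is not lone, $h(e)$ is the least arithmetic genus of a
connected subcurve $U$ with $e\in\partial U$ and $|\partial U|\leq 2$.
\end{definition}

We associate three further numbers to a family:
\begin{enumerate}
\item[$\bullet$] $\delta$ is the sum of $\ell_e$ over all nodes,
\item[$\bullet$] $\hh$ is the sum of $h(e)$ over all nodes which are not lone,
\item[$\bullet$] $s$ is the number of fibers which contain a thin lone node.
\end{enumerate}
We will see in Section \ref{levels} that $s=0$ whenever the generic fiber
carries a level $n\geq 3$ structure.

\subsection{Height inequalities}
Over $\C$, the Bogomolov-Miyaoka-Yau inequality for a family with non-ruled
total space takes the form
$$\kappa\leq (2g-2)(2q-2)+3\delta\, .$$
The coefficient of $\delta$ is independent of $g$. The inequality is false in
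characteristic $p$ \cite{Szpiro}. Our main step is the following substitute.

\begin{theorem}\label{bmy}
There is an absolute constant $C_0$ such that, for $p>(2g)^{3g}$, every
separable family satisfies
$$\kappa\ \leq\ (2g-2)^2\max(2q-2+s,\,0)\ +\ C_0\,(\delta+\hh)\, .$$
\end{theorem}

For general curves of large genus, the last term is negligible.

\begin{proposition}\label{slope}
Let $\tau>0$. For all $g\geq g_0(\tau)$ and all $p$, there is a proper closed
subset $\cZ\subset\cM_g$, defined over $\mathbb{F}_p$, such that
$$\kappa\geq\tau\,(\delta+\hh)$$
for every family whose generic fiber does not lie in $\cZ$.
\end{proposition}

We fix $g_0$ and $\cZ$ by taking $\tau=2C_0$. Theorem \ref{bmy},
Proposition \ref{slope}, and the positivity of $\kappa$ together yield the
next result.

\begin{theorem}\label{height}
Let $g\geq g_0$ and $p>(2g)^{3g}$. Every separable family whose generic fiber
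does not lie in $\cZ$ satisfies
$$0\ <\ \kappa\ \leq\ 8(g-1)^2\,(2q-2+s)\, .$$
\end{theorem}

Szpiro's inequality \cite{Szpiro} has the same shape, but counts {\em all} the
singular fibers. With a level structure, the bound of Theorem \ref{height}
does not involve the places of bad reduction. We therefore obtain a finiteness
statement of Shafarevich type in which these places are not fixed.

\begin{corollary}\label{finite}
Let $g$, $p$, and $n$ be as in Theorem \ref{main}. Let $B$ be a curve over a
finite field $\mathbb{F}$ of characteristic $p$ which contains the $n$-th roots
of unity. Only finitely many rational maps $B\dashrightarrow\cM_g[n]$ defined
over $\mathbb{F}$ have nonzero differential and image not lying over $\cZ$.
\end{corollary}

\subsection{Remaining cases}
In low genus, rational curves occur at every level. Moret-Bailly \cite{MB} has
constructed non-isotrivial genus 2 pencils whose Jacobians have good reduction
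everywhere.

Our results do {\em not} cover $\cM_g$ itself or level 2, where thin lone nodes
occur. They also do not cover primes $p\leq(2g)^{3g}$. The size of the bound on
$p$ is dictated by Lemma \ref{residue}. We have not estimated $g_0$.

\subsection{Methods and earlier work}
We study the rank 2 bundle defined by the Kodaira-Spencer class, as in Szpiro
\cite{Szpiro}. See Kim \cite{Kim} for height inequalities under a maximal rank
hypothesis on the Kodaira-Spencer map. The use of a destabilizing line bundle
together with the Hodge index theorem follows Reider \cite{Reider} and, in
characteristic $p$, Shepherd-Barron \cite{SB}.

The hard case is when the bundle is very unstable. The destabilizing line
bundle then defines a foliation, and Theorem \ref{bmy} is reduced to two
estimates along the singular fibers. These estimates, proven in
Section \ref{local}, are the new part of the argument. They use the index
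formula of Camacho and Sad \cite{CS} on trees of rational curves, much as in
proofs of the separatrix theorem \cite{Toma}.

Proposition \ref{slope} contains the statement that the slope of $\oM_g$ tends
to 0. The asymptotic behavior of the slope is the subject of recent work of
Bakker and Grushevsky \cite{BG}, and we claim no novelty for that statement.
A short proof is included in the Appendix for completeness.

\section{The Kodaira-Spencer bundle}

\subsection{The surface}
Let $f:X\rightarrow B$ be a separable family, let $p>(2g)^{3g}$, and let
$$G=2g-2\, .$$
Let $S\subset B$ be the set of points whose fiber either contains a thin lone
node or has total thickness $\sum_e\ell_e\geq G^2$. The degree of
$N=\omega_B(S)$ satisfies
\begin{equation}\label{nu}
\nu=\deg N\ \leq\ 2q-2+s+\delta/G^2\, .
\end{equation}

Let $Y\rightarrow X$ be the minimal resolution of the singular points lying
over $S$. Let $\Sigma$ be the set of nodes of the fibers over $B\setminus S$.
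For $e\in\Sigma$, we have $\ell_e<G^2<p$. Therefore, $Y$ is the coarse space of
a nonsingular tame Deligne-Mumford stack $\cY$ with the chart
\begin{equation}\label{chart}
x=\xi^{\ell_e}\, ,\qquad y=\eta^{\ell_e}\, ,\qquad t=\xi\eta
\end{equation}
at $e\in\Sigma$, on which $\mu_{\ell_e}$ acts with weights $(1,-1)$. Lengths
computed in the chart contribute to intersection numbers with the factor
$1/\ell_e$. We omit pull-backs from the notation.

Let $\cF$ be the bundle of 1-forms on $\cY$ with logarithmic poles along the
fibers over $S$. There is an exact sequence
\begin{equation}\label{ks}
0\rightarrow N\rightarrow\cF\rightarrow\omega\otimes I_\Sigma\rightarrow 0
\end{equation}
which, by separability, does not split on the generic fiber. Hence,
$$c_1(\cF)=\omega+N\, ,\qquad c_2(\cF)=G\nu+\sigma\, ,\qquad
\sigma=\sum_{e\in\Sigma}\frac{1}{\ell_e}\ \leq\ \delta\, .$$

For a $\Q$-divisor $A$ on $Y$ of degree $u_AG$ on the fibers, let
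\begin{equation}\label{J}
J(A)=-(A-u_A\omega)^2=-A^2+2u_A\,\omega\cdot A-u_A^2\kappa\, .
\end{equation}
By the Hodge index theorem, $J(A)\geq 0$.

\subsection{Instability}

\begin{proposition}\label{unstable}
There is a rational number $d\geq 1$ such that, with $u=d/G$,
\begin{equation}\label{crude}
d\nu\ \geq\ u^2\kappa-\delta\, .
\end{equation}
If $u<\frac14$, there are moreover an effective divisor $T$ on $\cY$ of degree
$d$ on the fibers and a map
$$\theta:\omega(-T)\rightarrow\cF$$
which lifts the inclusion $\omega(-T)\subset\omega$ and has a finite zero
scheme. The degree $z$ of the zero scheme satisfies
\begin{equation}\label{chern}
d\nu=\omega\cdot T-T^2-\sigma+z\, .
\end{equation}
\end{proposition}

\paragraph{Proof.}
Suppose first that all Frobenius pull-backs of $\cF$ are semistable on the
generic fiber. The same holds after pull-back to a nonsingular projective
surface which is generically finite over $\cY$. A rank 2 bundle on such a
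surface which is strongly semistable for a nonzero nef class satisfies
$c_1^2\leq 4c_2$ by \cite[Theorem 3.2]{Langer}. Using the class of a fiber, we
find
$$\kappa+2G\nu\leq 4G\nu+4\sigma\, ,$$
which implies \eqref{crude} with $d=g-1$ and $u=\frac12$.

Otherwise, let $r\geq 1$ be the least power of $p$ for which the Frobenius
pull-back $\cF^{(r)}$ is unstable on the generic fiber. Let
$L\subset\cF^{(r)}$ be the saturated extension of the destabilizing line
bundle. Since $L$ has positive degree on the fibers, $L$ maps nontrivially to
$\omega^{r}$. So $L=\omega^r(-rT)$ for an effective $\Q$-divisor $T$ of fiber
degree $d=uG$ with $0\leq u<\frac12$. Let $r^2z$ be the degree of the zero
scheme of $L\rightarrow\cF^{(r)}$. Then,
$$G\nu+\sigma=c_2(\cF)=(\omega-T)\cdot(N+T)+z\, ,$$
which is \eqref{chern}. Inequality \eqref{crude} follows from
$$\omega\cdot T-T^2=(1-2u)\,\omega\cdot T+u^2\kappa+J(T)\ \geq\ u^2\kappa\, .$$

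If $r=1$, then $d$ is an integer, and $d\neq 0$ because \eqref{ks} does not
split generically. If $r>1$, the minimality of $r$ and Cartier descent show
that the canonical connection along the generic fiber does not preserve $L$.
The second fundamental form
$L\rightarrow(\cF^{(r)}/L)\otimes\omega$ is then nonzero, so $r(1-2u)\leq 1$.
We conclude $u\geq\frac14$ and $d\geq G/4\geq 1$.
\qed

\subsection{The main inequality}\label{mainineq}
Inequality \eqref{crude} suffices when $u$ is bounded away from 0. Until
Section \ref{endproof}, we assume
$$u\leq\frac{1}{520}\, .$$
We decompose the divisor $T$ of Proposition \ref{unstable} as
$$T=V+D_1+D_2+\cdots\, ,$$
where $V$ is vertical and $D_j$ is the reduced union of the horizontal
components of multiplicity at least $j$. Let $D_0=T$. Let $u_jG\in\Z$ be the
fiber degree of $D_j$, so
$$u_0=u=\sum_{j\geq 1}u_j\, .$$
For $j\geq 1$, let $\rho_j=(\omega+D_j)\cdot D_j$.

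\begin{lemma}\label{adj}
For $j\geq 1$, the number $\rho_j$ is a sum of local terms $\rho_j(y)\geq 0$
over the points $y\in D_j$. At a node $e\in\Sigma\cap D_j$,
$$\rho_j(e)\ \geq\ \max\Big(\frac{1}{\ell_e}\, ,\ 1-\frac{1}{\ell_e}\Big)\, .$$
\end{lemma}

\paragraph{Proof.}
Since $d<p$, the map $D_j\rightarrow B$ is generically \'etale. By adjunction,
$\rho_j$ is the degree of $\omega_{D_j/B}$. We define $\rho_j(y)$ to be the
contribution of $y$ to the zero scheme of the canonical section of
$\omega_{D_j/B}$, the different.

In the chart \eqref{chart}, the completed local ring of $D_j$ at $e$ is a free
$k[[t]]$-algebra of some rank $r$. Since $t=\xi\eta$, we have $r\geq 2$. Since
$\mu_{\ell_e}$ acts freely where $t\neq 0$, the rank is divisible by $\ell_e$.
The colength of the different is the valuation of the discriminant. The
algebra is local, so the trace form has rank at most 1 modulo $t$. Hence,
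$\ell_e\,\rho_j(e)\geq r-1$.
\qed \vspace{8pt}

In the chart \eqref{chart}, we write $\theta=\alpha\,d\xi+\beta\,d\eta$. The
divisor $T$ is defined by $\theta\wedge dt=0$, so has the equation
\begin{equation}\label{Teq}
\alpha\xi-\beta\eta=0\, .
\end{equation}
In particular, {\em $T$ passes through every node of $\Sigma$}. A node of
$\Sigma$ is {\em internal} if both branches lie in $T$ and is {\em exposed}
otherwise. At an internal node,
\begin{equation}\label{internal}
\theta=a\,\eta\,d\xi+b\,\xi\,d\eta
\end{equation}
for regular functions $a$ and $b$, so the node contributes at least $1/\ell_e$
to $z$.

Let $z^\circ(y)\geq 0$ be the contribution of the point $y$ to $z$, decreased
by $1/\ell_e$ if $y$ is an internal node $e$. Let
$$\sigma^\circ=\sum_{e\ \mathrm{exposed}}\frac{1}{\ell_e}\, ,\qquad
I=\omega\cdot V+\sum_y z^\circ(y)+\sum_{j\geq 1}\rho_j+\sum_{j\geq 0}J(D_j)\, .$$
Every term of $I$ is nonnegative.

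\begin{proposition}\label{global}
We have \ $d\nu\ \geq\ u^2\kappa+(I-\sigma^\circ)-4uI$.
\end{proposition}

\paragraph{Proof.}
We substitute $\omega\cdot D_j=\rho_j-D_j^2$ for $j\geq 1$ in \eqref{chern}
and apply \eqref{J} to all the $D_j$:
\begin{eqnarray*}
d\nu&=&I-\sigma^\circ+\sum_{j\geq 0}\big(u_j^2\kappa-2u_j\,\omega\cdot D_j\big)\\
&\geq&I-\sigma^\circ+u^2\kappa+\sum_{j\geq 1}u_j^2\kappa-4u\,\omega\cdot T\, .
\end{eqnarray*}
The same substitutions give $\omega\cdot T\leq I+\sum_{j\geq 1}u_j^2\kappa$.
Since $4u\leq 1$, the claim follows.
\qed

\section{Estimates along the singular fibers}\label{local}

All fibers, subcurves, and nodes in Sections \ref{clusters}--\ref{second} lie
over $B\setminus S$. These fibers of $Y$ are stable curves.

\subsection{Energy and clusters}\label{clusters}
For $j\geq 0$, let $\Phi_j$ be a vertical $\Q$-divisor over $B\setminus S$
which has the same degree as $D_j-u_j\omega$ on every fiber component there.
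By the Hodge index theorem, $J(D_j)\geq-\Phi_j^2$. For a node $e$, let
$\ell_e\,x_j(e)$ be the difference of the coefficients of $\Phi_j$ on the two
branches. Then,
$$-\Phi_j^2=\sum_e\ell_e\,x_j(e)^2\, ,\qquad
(D_j-u_j\omega)\cdot U=\sum_{e\in\partial U}\pm x_j(e)$$
for every subcurve $U$. We define the {\em energy} of a node by
$$E(e)=\sum_{j\geq 0}\ell_e\,x_j(e)^2\, .$$
We have $\sum_jJ(D_j)\geq\sum_eE(e)$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{energy}
\sum_{e\in\partial U}E(e)\ \geq\ \frac{1}{c(U)}\sum_{j\geq 0}
\big((D_j-u_j\omega)\cdot U\big)^2\, ,\qquad
c(U)=\sum_{e\in\partial U}\frac{1}{\ell_e}\, .
\end{equation}

A {\em cluster} is a connected component $R$ of the support of $V$. For a
cluster of arithmetic genus $\gamma$ with $m$ boundary nodes,
$$\omega\cdot R=2\gamma-2+m\, .$$
By stability, $m\geq 3$ if $\gamma=0$. An exposed node either lies in the
boundary of exactly one cluster or lies on no cluster. In the second case, the
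node is {\em free}. A free node $e$ lies on $D_1$, so by Lemma \ref{adj},
\begin{equation}\label{free}
\rho_1(e)-\frac{1}{\ell_e}\geq 0\, ,\qquad\text{and}\qquad
\rho_1(e)-\frac{1}{\ell_e}\geq\frac13\ \ \text{if $e$ is thick}\, .
\end{equation}

To a cluster $R$, we assign the following part of $I$:
$$I(R)=\omega\cdot V_R+\sum_{y\in R}\big(z^\circ(y)+\rho_1(y)\big)\, ,$$
where $V_R$ is the part of $V$ supported on $R$. Certainly,
$I(R)\geq 2\gamma-2+m$.

\subsection{Residues}

\begin{lemma}\label{residue}
For a cluster $R$ of genus $0$, we have $I(R)\geq m-1$.
\end{lemma}

\paragraph{Proof.}
We first show that there is a point $y\in R$ of one of two kinds:
\begin{enumerate}
\item[(i)] $y$ is not an internal node, and $\theta$ vanishes at $y$,
\item[(ii)] $y$ is an internal node, and $a(y)=b(y)=0$ in \eqref{internal}.
\end{enumerate}
Suppose there is no such point. The dual graph of $R$ is a tree, so $R$ has
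more components than internal nodes. We can therefore find constants
$w_C\in k$, indexed by the components $C\subset R$ and not all zero, with
$$b(e)\,w_C=a(e)\,w_{C'}$$
at every internal node $e$, where $C=\{\xi=0\}$ and $C'=\{\eta=0\}$. We set
$w_{C}=0$ for the other components of the fiber.

Let $C$ be a component with $w_C\neq 0$. Since (ii) is excluded, $a(e)\neq 0$
at every internal node on $C=\{\xi=0\}$. Since $C\subset T$, we can rescale
$\theta$ to a 1-form with a logarithmic pole of residue 1 at the generic point
of $C$. We subtract $dt/t$ and restrict to $C$. The result is a rational
1-form $\chi$ on $C$ which does not depend on the rescaling.
\begin{enumerate}
\item[$\bullet$] At a nonsingular point of the fiber, the coefficient of $dt$
in $\theta$ is a unit, so $\chi$ is regular.
\item[$\bullet$] At a node $e\in\partial R$, the function $\alpha$ is a unit and
$\xi$ divides $\beta$. So $\chi+d\eta/\eta$ is regular, and the residue of
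$\chi$ on $C$ is $-1/\ell_e$.
\item[$\bullet$] At an internal node $e$, we have $\chi=(b/a-1)\,d\eta/\eta$,
with residue $(w_{C'}/w_C-1)/\ell_e$ on $C$.
\end{enumerate}
By the residue theorem,
$$\sum_{e\in C}\frac{w_{C'}-w_C}{\ell_e}=0\quad\text{in }k\, ,$$
where $C'$ denotes the other component through $e$. Hence, the principal minor
of the intersection matrix of the fiber indexed by the support of $w$ vanishes
modulo $p$.

The support of $w$ is not the whole fiber. By the matrix-tree theorem, the
minor is, up to sign, a nonempty sum of distinct square-free monomials in the
numbers $1/\ell_e$. After multiplication by $\prod_e\ell_e$, we obtain a nonzero
integer of absolute value at most
$$\prod_e(1+\ell_e)\ \leq\ \Big(1+\frac{G^2}{3g-3}\Big)^{3g-3}\ <\ (2g)^{3g}\ <\ p\, .$$
Here, we have used that the fiber has at most $3g-3$ nodes and total thickness
less than $G^2$. The contradiction proves the existence of $y$.

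We must now show $I(R)\geq\omega\cdot R+1$. If $y$ is not a node, then
$z^\circ(y)\geq 1$. If $y$ is a node $e$, then $z^\circ(e)\geq 1/\ell_e$, and
by \eqref{Teq}, the multiplicity of $T$ at the origin of the chart exceeds that
of $R$. So either $e\in D_1$ and $\rho_1(e)\geq 1-1/\ell_e$, or a component $C$
has multiplicity at least 2 in $V_R$. In the latter case,
$$\omega\cdot V_R\geq\omega\cdot R+\omega\cdot C\geq\omega\cdot R+1$$
by stability.
\qed

\subsection{The first estimate}

\begin{proposition}\label{est1}
We have \ $I-\sigma^\circ\ \geq\ -2uI$.
\end{proposition}

\paragraph{Proof.}
By \eqref{free} and the inequality $\omega\cdot V\leq I$, it is enough to prove
\begin{equation}\label{goal1}
I(R)+\sum_{e\in\partial R}\Big(E(e)+\sum_{j\geq 2}\rho_j(e)\Big)\ \geq\
c(R)-2u\,\omega\cdot R
\end{equation}
for every cluster $R$. If $\gamma\geq 1$, then $I(R)\geq m\geq c(R)$. If
$\gamma=0$ and at least two boundary nodes have $\ell_e\geq 2$, then
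$I(R)\geq m-1\geq c(R)$ by Lemma \ref{residue}.

Two cases with $\gamma=0$ remain. Let $X_j=(D_j-u_j\omega)\cdot R$. The
components adjacent to $R$ do not occur in $V$, so
$$\sum_{j\geq 0}|X_j|\ \geq\ \sum_{j\geq 1}X_j-X_0\ =\ -V\cdot R\ \geq\ c(R)\ \geq\ 2\, .$$
Every real number $X$ satisfies
$$X^2\geq|X|-\mathrm{dist}(X,\Z)\qquad\text{and}\qquad X^2\geq|X|-\tfrac14\, .$$
The divisor $R$ is Cartier on $Y$ away from the boundary nodes with
$\ell_e\geq 2$.
\begin{enumerate}
\item[$\bullet$] Suppose all boundary nodes have $\ell_e=1$, so $c(R)=m$. All
the numbers $D_j\cdot R$ are integers, hence
$\sum_jX_j^2\geq c(R)-2u\,\omega\cdot R$. By \eqref{energy}, the energy of
$\partial R$ is at least $1-2u\,\omega\cdot R$.
\item[$\bullet$] Suppose exactly one boundary node $e$ has $\ell_e\geq 2$, so
$c(R)\leq m-\frac12$. For $j\geq 2$, either $e\notin D_j$ and $D_j\cdot R$ is
an integer, or $\rho_j(e)\geq\frac12$. In both cases,
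$$X_j^2+\rho_j(e)\geq|X_j|-u_j\,\omega\cdot R\, .$$
For $j=0,1$, we use $X_j^2\geq|X_j|-\frac14$. By \eqref{energy}, the sum over
$\partial R$ in \eqref{goal1} is at least
$$\frac{c(R)-\frac12-u\,\omega\cdot R}{c(R)}\ \geq\ \frac34-u\,\omega\cdot R\, .$$
\end{enumerate}
In each case, \eqref{goal1} follows from $I(R)\geq m-1$.
\qed

\subsection{The second estimate}\label{second}
Proposition \ref{est1} leaves an error of order $u$, while the gain in
Proposition \ref{global} is of order $u^2$. We will show that most exposed
nodes contribute a definite surplus. Let
$$\epsilon=\frac{1}{256}\, .$$

\begin{definition}
A {\em pocket} is a connected subcurve $U$ with $|\partial U|\leq 2$ and
$u\,\omega\cdot U\leq\epsilon$. A node is {\em deep} if it is thin and does not
lie in the boundary of a pocket.
\end{definition}

Let $n_{\mathrm{exp}}$ and $n_{\mathrm{deep}}$ be the numbers of exposed and of
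deep nodes. By the choice of $S$, a deep node $e$ is not lone. The subcurve $U$
which realizes $h(e)$ is not a pocket and has $\omega\cdot U\leq 2h(e)$. So
$2u\,h(e)>\epsilon$, and
\begin{equation}\label{deep}
n_{\mathrm{deep}}\ \leq\ 512\,u\,\hh\, .
\end{equation}

\begin{proposition}\label{est2}
We have \ $I-\sigma^\circ\ \geq\ \frac{1}{64}\,n_{\mathrm{exp}}-3\,n_{\mathrm{deep}}$.
\end{proposition}

\paragraph{Proof.}
A fiber component $C$ is {\em light} if $u\,\omega\cdot C\leq\epsilon$. All
components of a pocket are light. Since $uG=d\geq 1$, a light component is
never a whole fiber. Let $Q$ be the union of the light components which are not
contained in $T$. All nodes on $Q$ are exposed.

\vspace{6pt}
\noindent{\em Step 1. The nodes on $Q$.} Since $T$ passes through every node,
each branch of $Q$ at a node $e$ contributes at least $1/\ell_e$ to $T\cdot Q$.
The number of components of $Q$ is at most $2n_{\mathrm{exp}}$. From
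$\ell x^2\geq 2|x|-1/\ell$, we obtain
\begin{equation}\label{onQ}
\sum_{e\in\partial Q}E(e)\ \geq\ 2\,(T-u\omega)\cdot Q-c(Q)\ \geq\
\sum_{e\in Q}\frac{1}{\ell_e}-4\epsilon\,n_{\mathrm{exp}}\, .
\end{equation}
So the energy of $\partial Q$ covers the terms of $\sigma^\circ$ indexed by the
nodes on $Q$, up to a total error of $\frac{1}{64}n_{\mathrm{exp}}$. After
removing these terms from $I$ and from $\sigma^\circ$, we must find a surplus
of $\frac{1}{32}$ per exposed node, with a loss of at most 3 per deep node.

\vspace{6pt}
\noindent{\em Step 2. Free nodes.} A free node on $Q$ has surplus
$\rho_1(e)\geq\frac12$. A thick free node has surplus at least $\frac13$ by
\eqref{free}. A thin free node which is not on $Q$ has no light branch, so is
deep, and has nonnegative surplus by \eqref{free}.

\vspace{6pt}
\noindent{\em Step 3. The boundary of a cluster.} Let $R$ be a cluster of genus
$\gamma$. We divide the $m$ boundary nodes into four types:
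\begin{enumerate}
\item[(1)] nodes on $Q$,
\item[(2)] thick nodes not on $Q$,
\item[(3)] thin nodes not on $Q$ which are not deep,
\item[(4)] deep nodes not on $Q$.
\end{enumerate}
Let $m_i$ be the number of nodes of type $(i)$. The energy $E_3$ of the nodes
of type (3) has not been used in \eqref{onQ}. The surplus of $R$ is therefore
at least
$$\Delta(R)=I(R)+E_3-\tfrac13m_2-m_3-m_4\, .$$
By Lemma \ref{residue},
\begin{equation}\label{surplus}
\Delta(R)\ \geq\ \max(2\gamma-2,\,-1)+m_1+\tfrac23m_2+E_3\, .
\end{equation}
We will prove
\begin{equation}\label{goal2}
\Delta(R)\ \geq\ \tfrac{1}{32}\,m-3\,m_4\, .
\end{equation}

For each node $e$ of type (3), choose a pocket $U_e$ with $e\in\partial U_e$.
The branch of $e$ outside $R$ lies neither in $T$ nor in $Q$. So that branch is
not light and lies in no pocket, and $U_e$ contains the branch in $R$.

Let $W$ be a connected component of the union of the $U_e$. If two connected
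subcurves, each with at most two boundary nodes, meet, then their union also
has at most two boundary nodes. Indeed, unless one contains the other, each has
a boundary node which is interior to the union. Hence $|\partial W|\leq 2$.
Since $e\in\partial W$ whenever $U_e\subset W$, the subcurve $W$ accounts for
at most two nodes of type (3), and
$$u\,\omega\cdot W\leq 2\epsilon\, .$$
By stability, $W$ has positive arithmetic genus. So at most $\gamma$ of the
subcurves $W$ are contained in $R$. Each of the others has a node of
$\partial R$ in its interior, and such a node is of type (1). We conclude
\begin{equation}\label{count}
\#\{W\}\leq\gamma+m_1\, ,\qquad m_3\leq 2\gamma+2m_1\, .
\end{equation}

\vspace{6pt}
\noindent{\em Step 4. Proof of \eqref{goal2}.} By \eqref{count}, we have
$m-m_4\leq 3m_1+m_2+2\gamma$. Then \eqref{surplus} gives
$$\Delta(R)\geq\tfrac29(m-m_4)-2\, ,$$
which implies \eqref{goal2} if $m_4\geq 1$ or $m\geq 11$. Let $m_4=0$ and
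$m\leq 10$. The right side of \eqref{surplus} is at least
$\frac13\geq\frac{m}{32}$, apart from two cases:
\begin{enumerate}
\item[$\bullet$] $\gamma=0$ and $m_1+m_2\leq 1$. Since $m\geq 3$, the bounds
\eqref{count} force $m_1=1$ and $m_3=2$. There is a single subcurve $W$, and
$\partial W$ consists of the two nodes of type (3).
\item[$\bullet$] $\gamma=1$ and $m_1=m_2=0$. Then $m=m_3$ is 1 or 2. We reset
$W=R$, so $u\,\omega\cdot W\leq 2u\leq 2\epsilon$.
\end{enumerate}
In both cases, $m\leq 3$ and $\Delta(R)\geq E_3$. The boundary $\partial W$ is
the set of nodes of type (3), so $\frac12\leq c(W)\leq 2$ and
$V\cdot W\leq-c(W)$.

If $D_1$ does not meet $W$, then $(T-u\omega)\cdot W\leq-c(W)$, and
\eqref{energy} gives $E_3\geq\frac12$. If $D_1$ meets $W$, then
$D_1\cdot W\geq\frac12$ because $2W$ is Cartier on $Y$, and \eqref{energy} gives
$$E_3\ \geq\ \tfrac12\big(\tfrac12-2\epsilon\big)^2\ >\ \tfrac{3}{32}\, .$$
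So \eqref{goal2} always holds. Summing over the free nodes and the clusters
proves the Proposition.
\qed

\subsection{Proof of Theorem \ref{bmy}}\label{endproof}
Suppose first $u\leq\frac{1}{520}$. If $I-\sigma^\circ\geq 4uI$,
Proposition \ref{global} gives $d\nu\geq u^2\kappa$. Otherwise, since
$\sigma^\circ\leq n_{\mathrm{exp}}$, Proposition \ref{est2} implies
$$I\ \leq\ 65\,(I-\sigma^\circ)+192\,n_{\mathrm{deep}}\ \leq\
\tfrac12I+192\,n_{\mathrm{deep}}\, .$$
By \eqref{deep}, we have $I\leq 384\cdot 512\,u\,\hh$. Propositions \ref{global}
and \ref{est1} then yield
$$d\nu\ \geq\ u^2\kappa-6uI\ \geq\ u^2\big(\kappa-6\cdot 384\cdot 512\,\hh\big)\, .$$
If $u>\frac{1}{520}$, inequality \eqref{crude} gives
$d\nu\geq u^2(\kappa-520^2\,\delta)$.

Since $d\geq 1$, we have $d\,\delta/G^2\leq u^2\delta$. By \eqref{nu}, we obtain
in all cases
$$d\,(2q-2+s)\ \geq\ u^2\big(\kappa-C_0(\delta+\hh)\big)\, ,\qquad C_0=2\cdot 10^6\, .$$
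The Theorem follows from $d/u^2=G^2/d\leq G^2$. \qed

\section{Curves in $\cM_g[n]$}\label{levels}

\begin{lemma}\label{level}
Let $n\geq 3$ be prime to $p$. A nonsingular curve over $k(B)$ with a level $n$
structure extends to a family over $B$ with $s=0$.
\end{lemma}

\paragraph{Proof.}
The Jacobian has semistable reduction by Raynaud's criterion
\cite[Expos\'e IX]{SGA7}, so the curve has stable reduction \cite{DM}. Let
$\Gamma$ be the dual graph of a fiber. By the Picard-Lefschetz formula
\cite[Expos\'e IX]{SGA7}, inertia acts on the $n$-torsion through the pairing
$$\Big\langle\sum_ea_e\,e\, ,\ \sum_eb_e\,e\Big\rangle=\sum_e\ell_e\,a_eb_e$$
on $H_1(\Gamma,\Z)$. The action is trivial, so the pairing is divisible by $n$.

Let $e$ be a lone node. If $e$ is a loop of $\Gamma$, then
$\ell_e=\langle e,e\rangle$. Otherwise, the ends of $e$ cannot be separated in
$\Gamma\setminus e$ by removing one edge. By Menger's theorem, they are joined
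in $\Gamma\setminus e$ by two paths with no common edge. We obtain two cycles
with pairing $\pm\ell_e$. In both cases, $n$ divides $\ell_e$, so $e$ is thick.
\qed

\paragraph{Proof of Theorem \ref{main}.}
Let $B$ be the nonsingular projective model of a curve in $\cM_g[n]$ which does
not lie over $\cZ$. The map $B\dashrightarrow\cM_g[n]$ is generically an
immersion, and $\cM_g[n]$ is \'etale over $\cM_g$. The family given by
Lemma \ref{level} is therefore separable. By Theorem \ref{height},
$$0<\kappa\leq 8(g-1)^2(2q-2)\, ,$$
so $q\geq 2$. On a uniruled variety, separably or not, the curves of geometric
genus 0 are Zariski dense.
\qed

\paragraph{Proof of Corollary \ref{finite}.}
The class $\kappa$ is ample on the coarse space of $\oM_g$ \cite{Cornalba},
hence also on the normalization of that space in the function field of
$\cM_g[n]$. By Lemma \ref{level} and Theorem \ref{height}, the maps in question
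have bounded degree. Over a finite field, there are only finitely many maps of
bounded degree from $B$ to a projective variety.
\qed

\vspace{20pt}
\begin{center}{\Large{\sf Appendix: Effective divisors in large genus}}\end{center}

\noindent{\large{\bf A1. Volumes}}
\vspace{8pt}

We prove Proposition \ref{slope}. Until Section A4, we work over $\C$. We write
$\kappa$ for the ample class $\kappa_1$ on $\oM_{g,n}$ and $\delta_0$ for the
divisor of curves with a nonseparating node. For a divisor class $L$ on a space
of dimension $r$, let
$$\vv(L)=\mathrm{vol}(L)/r!\, .$$
On a moduli stack, the volume is computed on a nonsingular finite cover and
divided by the degree. We use three known results.
\begin{enumerate}
\item[(V1)] On the big cone, the volume is of class $C^1$, and its derivative
along a prime divisor is $r$ times the restricted volume \cite{BFJ}. The
restricted volume is at most the volume of the restriction.
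\item[(V2)] The Weil-Petersson volumes
$V_{g,n}=(2\pi^2)^{3g-3+n}\,\vv(\kappa)$ satisfy, for fixed $n$,
$$V_{g,n}\ \asymp\ \frac{(2g-3+n)!\,(4\pi^2)^{2g-3+n}}{\sqrt g}$$
by \cite[Theorem 1.2]{MZ}.
\item[(V3)] Mirzakhani's bound $V_{g,n}(L)\leq e^{\sum L_i/2}\,V_{g,n}$ for the
volume polynomials \cite{Mirz} reads, for $x_i\geq 0$,
$$\vv\Big(\kappa+\sum_ix_i\psi_i\Big)\ \leq\ e^{\pi\sum_i\sqrt{x_i}}\ \vv(\kappa)\, .$$
\end{enumerate}

\begin{lemma}\label{fib}
Let $h\geq 3$, and let $\pi:\oM_{h,n+1}\rightarrow\oM_{h,n}$ be the forgetful
map. Let $L$ be a divisor class of fiber degree $l>0$, and let $A$ be a nef
class of fiber degree $1$. Then,
$$\vv(L)\ \leq\ l\cdot\vv\big(\pi_*(L\cdot A)\big)\, .$$
\end{lemma}

\paragraph{Proof.}
We work on the coarse spaces, which are normal and $\Q$-factorial. By
continuity, we may assume $L$ and $A$ are rational and $A$ is ample. Let $W$ be
a general member of a very ample system $|rA|$. A nonzero section of $mL$
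vanishes along $W$ to order at most $ml/r$, and
$h^0(W,mL-jW)\leq h^0(W,mL)$. Hence,
$$\vv(L)\leq\frac lr\,\vv(L|_W)\, .$$
We may assume $L|_W$ is big. Let $\widetilde W\rightarrow W$ be a normal
projective model of the Galois closure of $W$ over $\oM_{h,n}$ on which the
Galois group acts. Let $\widetilde L$ be the average of the conjugates of $L$
on $\widetilde W$. By the log-concavity of the volume
\cite[Theorem 11.4.9]{Laz}, we have $\vv(L|_{\widetilde W})\leq\vv(\widetilde L)$.
The class $\widetilde L$ differs from the pull-back of $\pi_*(L\cdot A)$ by
divisors contracted by $\widetilde W\rightarrow\oM_{h,n}$, and these cannot
increase the volume. After dividing by the degree of
$\widetilde W\rightarrow W$, we find
$\vv(L|_W)\leq r\,\vv(\pi_*(L\cdot A))$.
\qed

\vspace{12pt}
\noindent{\large{\bf A2. Nonseparating nodes}}

\begin{proposition}\label{irr}
For every $\tau>0$, the class $\kappa-\tau\delta_0$ is big on $\oM_g$ for all
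large $g$.
\end{proposition}

\paragraph{Proof.}
On $\oM_g$, let
$$P_g(t)=\vv(\kappa-t\delta_0)/\vv(\kappa)\, ,\qquad t\geq 0\, .$$
The function $P_g$ is continuous and nonincreasing, with $P_g(0)=1$. Let
$t_g<\infty$ be its first zero. We must show $t_g\rightarrow\infty$.

Let $h=g-1$. The pull-back of $\delta_0$ to $\oM_{h,2}$ is the sum of
$\delta_0-\psi_1-\psi_2$ and an effective divisor. By (V1), for $t<t_g$,
$$-\frac{d}{dt}\,\vv(\kappa-t\delta_0)\ \leq\ \vv(L)\, ,\qquad
L=\kappa+t\psi_1+t\psi_2-t\delta_0\ \ \text{on }\oM_{h,2}\, .$$
Let $\delta_{12}$ be the divisor where the two markings meet. Then,
$$L=\pi^*(\kappa+t\psi_1-t\delta_0)+(1+t)\psi_2+t\,\delta_{12}\, .$$
We apply Lemma \ref{fib} with $A=\psi_2/(2h-1)$, and then again with
$A=\psi_1/(2h-2)$. The resulting classes on $\oM_{h,1}$ and $\oM_h$ are
$$\Big(1+\frac{1+t}{2h-1}\Big)\kappa+t\psi_1-t\delta_0\qquad\text{and}\qquad
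\Big(1+\frac{1+t}{h-1}\Big)\kappa-t\delta_0\, .$$
Both fiber degrees are at most $2h(1+t)$. By (V2), $V_{g-1,0}/V_{g,0}=O(g^{-2})$.
Therefore, with an absolute constant $C$,
\begin{equation}\label{rec}
-P_g'(t)\ \leq\ C(1+t)^2e^{3t}\,P_{g-1}\big(\phi_g(t)\big)\, ,\qquad
\phi_g(t)=\frac{(g-2)\,t}{g-1+t}\, .
\end{equation}
The derivative $P_g'$ is negative at points arbitrarily close to $t_g$, so
\eqref{rec} implies $t_{g-1}\geq\phi_g(t_g)$.

Suppose $t_g\leq\tau$ for infinitely many $g$. Let
$C'=C(2+\tau)^2e^{3\tau+3}$, and fix $r$ with
$$\big(C'(\tau+2)\big)^r<r!\, .$$
Choose $g$ with $t_g\leq\tau$ so large that, for $1\leq j\leq r$,
$$t_{g+j}\leq\tau+1\qquad\text{and}\qquad
\phi_{g+j}(t)\geq t-\tfrac1r\ \ \text{on }[0,\tau+1]\, .$$
We start from $P_g\leq 1$ and integrate \eqref{rec} from $t$ to $t_{g+j}$. By
induction on $j\leq r$,
$$P_{g+j}(t)\ \leq\ \frac{C'^{\,j}}{j!}\Big(\tau+1+\frac jr-t\Big)^j\qquad
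\text{for }0\leq t\leq\tau+1\, .$$
For $j=r$ and $t=0$, we obtain $1<1$, a contradiction.
\qed

\vspace{12pt}
\noindent{\large{\bf A3. Separating nodes and disconnecting pairs}}
\vspace{8pt}

Consider the gluing maps to $\oM_g$ from
\begin{equation}\label{strata}
\oM_{h,1}\times\oM_{g-h,1}\qquad\text{and}\qquad\oM_{h,2}\times\oM_{g-h-1,2}\, ,
\end{equation}
which join the two curves along one and two nodes respectively. In both cases,
$h\geq 1$ denotes the smaller of the two genera.

\begin{proposition}\label{sep}
Let $\tau$ be a positive integer. For all large $g$, there are $m>0$ and a
nonzero section of $m\kappa$ on $\oM_g$ which vanishes to order at least
$\tau mh$ along every branch of each of the strata \eqref{strata}.
\end{proposition}

\paragraph{Proof.}
We expand a section in the smoothing parameters $q_e$ of the nodes of a
stratum. Once the terms of lower order vanish, the coefficient of
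$\prod q_e^{a_e}$ is a section of
$$m\kappa+\sum_ea_e(\psi_e+\psi_e')$$
on the product \eqref{strata}. For large $m$, these bundles have no higher
cohomology, since $\kappa$ is ample and the $\psi$ classes are nef. There are
at most $(\tau mh)^c$ monomials of order less than $\tau mh$, where
$c\in\{1,2\}$ is the number of nodes. By Riemann-Roch and (V3), the number of
linear conditions divided by $h^0(m\kappa)$ has upper limit, as
$m\rightarrow\infty$, at most
$$C\sum_h(\tau h)^2\,e^{4\pi\sqrt{\tau h}}\ \frac{V_{h,1}V_{g-h,1}}{V_{g,0}}\ +\
C\sum_h(\tau h)^2\,e^{4\pi\sqrt{\tau h}}\ \frac{V_{h,2}V_{g-h-1,2}}{V_{g,0}}\, ,$$
where $C$ is absolute. By (V2), the two quotients are bounded by constant
multiples of
$$\frac1g\binom{2g-4}{2h-2}^{-1}\qquad\text{and}\qquad\frac1g\binom{2g-4}{2h-1}^{-1}\, .$$
In the respective ranges of $h$, both are $O(4^{-h}/g)$. For fixed $\tau$, the
whole expression is $O(1/g)$, so is less than 1 for large $g$.
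\qed

\vspace{12pt}
\noindent{\large{\bf A4. Proof of Proposition \ref{slope}}}
\vspace{8pt}

We may assume $\tau$ is an integer, and we apply Propositions \ref{irr} and
\ref{sep} with $4\tau$ in place of $\tau$. The vanishing conditions are defined
over $\Q$. Since $\oM_g$ is smooth over $\Z$ with irreducible fibers \cite{DM},
the two sections can be chosen over $\Z_{(p)}$ with nonzero reductions modulo
$p$. The reductions satisfy the same vanishing conditions. Let
$\cZ\subset\cM_g$ be the union of their zero loci.

Consider a family whose generic fiber is not in $\cZ$. Both sections pull back
nontrivially to $B$, and the parameter $q_e$ has valuation $\ell_e$. The first
section yields
\begin{equation}\label{one}
\kappa\ \geq\ 4\tau\sum_{e\ \mathrm{nonseparating}}\ell_e\, .
\end{equation}

Let $\prod q_e^{a_e}$ be a monomial in the expansion of the second section at a
singular fiber. For a separating node, $a_e\geq 4\tau m\,h(e)$. Two
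nonseparating nodes disconnect the fiber exactly when they define, up to sign,
the same linear form on the first homology of the dual graph. So the
nonseparating nodes which are not lone fall into classes of size at least 2 in
which every pair disconnects. For such a pair,
$$a_e+a_{e'}\geq 4\tau m\,h(e)\, .$$
We order each class cyclically and sum over consecutive pairs to find
$\sum a_e\geq 2\tau m\sum h(e)$ on the class. Adding the orders of vanishing at
all points of $B$ gives
\begin{equation}\label{two}
\kappa\ \geq\ 4\tau\sum_{e\ \mathrm{separating}}\ell_e\qquad\text{and}\qquad
\kappa\ \geq\ 2\tau\,\hh\, .
\end{equation}
By \eqref{one} and \eqref{two}, we have $\tau\delta\leq\kappa/2$ and
$\tau\hh\leq\kappa/2$. \qed

\begin{thebibliography}{99}

\bibitem{BG} B. Bakker and S. Grushevsky, {\em The asymptotic slopes of
$\overline{M}_g$ and $\overline{A}_g$}, arXiv:2612.02343.

\bibitem{BFJ} S. Boucksom, C. Favre, and M. Jonsson, {\em Differentiability of
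volumes of divisors and a problem of Teissier}, J. Algebraic Geom. {\bf 18}
(2009), 279--308.

\bibitem{CS} C. Camacho and P. Sad, {\em Invariant varieties through
singularities of holomorphic vector fields}, Ann. of Math. {\bf 115} (1982),
579--595.

\bibitem{Cornalba} M. Cornalba, {\em On the projectivity of the moduli spaces
of curves}, J. Reine Angew. Math. {\bf 443} (1993), 11--20.

\bibitem{DM} P. Deligne and D. Mumford, {\em The irreducibility of the space of
curves of given genus}, Publ. Math. IHES {\bf 36} (1969), 75--109.

\bibitem{EH} D. Eisenbud and J. Harris, {\em The Kodaira dimension of the moduli
space of curves of genus $\geq 23$}, Invent. Math. {\bf 90} (1987), 359--387.

\bibitem{SGA7} A. Grothendieck, {\em Groupes de monodromie en g\'eom\'etrie
alg\'ebrique} (SGA 7 I), Lecture Notes in Math. {\bf 288}, Springer, 1972.

\bibitem{HM} J. Harris and D. Mumford, {\em On the Kodaira dimension of the
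moduli space of curves}, Invent. Math. {\bf 67} (1982), 23--88.

\bibitem{Kim} M. Kim, {\em Geometric height inequalities and the
Kodaira-Spencer map}, Compositio Math. {\bf 105} (1997), 43--54.

\bibitem{Langer} A. Langer, {\em Semistable sheaves in positive
characteristic}, Ann. of Math. {\bf 159} (2004), 251--276.

\bibitem{Laz} R. Lazarsfeld, {\em Positivity in algebraic geometry II},
Springer, 2004.

\bibitem{Mirz} M. Mirzakhani, {\em Growth of Weil-Petersson volumes and random
hyperbolic surfaces of large genus}, J. Differential Geom. {\bf 94} (2013),
267--300.

\bibitem{MZ} M. Mirzakhani and P. Zograf, {\em Towards large genus asymptotics
of intersection numbers on moduli spaces of curves}, Geom. Funct. Anal.
{\bf 25} (2015), 1258--1289.

\bibitem{MB} L. Moret-Bailly, {\em Familles de courbes et de vari\'et\'es
ab\'eliennes sur $\mathbb{P}^1$}, Ast\'erisque {\bf 86} (1981), 109--140.

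\bibitem{Reider} I. Reider, {\em Vector bundles of rank 2 and linear systems on
algebraic surfaces}, Ann. of Math. {\bf 127} (1988), 309--316.

\bibitem{SB} N. Shepherd-Barron, {\em Unstable vector bundles and linear
systems on surfaces in characteristic $p$}, Invent. Math. {\bf 106} (1991),
243--262.

\bibitem{Shioda} T. Shioda, {\em An example of unirational surfaces in
characteristic $p$}, Math. Ann. {\bf 211} (1974), 233--236.

\bibitem{Szpiro} L. Szpiro, {\em Propri\'et\'es num\'eriques du faisceau
dualisant relatif}, Ast\'erisque {\bf 86} (1981), 44--78.

\bibitem{Toma} M. Toma, {\em A short proof of a theorem of Camacho and Sad},
Enseign. Math. {\bf 45} (1999), 311--316.

\end{thebibliography}

\end{document}
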